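\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rmi}{\mathrm i}
\newcommand{\rmd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\Res}{Res}

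\title{Completeness of resonant waves outside convex bodies of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scattering resonances of the Dirichlet wave equation outside any convex body of revolution in $\RR^n$, $n\geq3$ odd, are complete. After an explicit time, which cannot be improved in general, every wave with compactly supported data is a limit in local energy of finite sums of resonant waves. After the same time, a wave whose resonance expansion vanishes is identically zero. This answers the completeness question of Lax--Phillips theory for a class of obstacles that contains spheroids, finite cylinders and cones. No smoothness or curvature is assumed. To our knowledge, the answer was previously known only for balls. The proof moves the contour in the inverse Laplace transform of the wave to infinity, with the help of a Riccati inequality on the negative axis and a phase space count near the imaginary axis.
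\end{abstract}

\maketitle

\section{Introduction}\label{s1}

In this paper we ask how much of a wave is recorded by the scattering resonances. The waves are the solutions $u(t)=C(t)u_0+S(t)u_1$ of
\begin{equation}\label{Cauchy}
\begin{cases}u''(t)=Au(t), & t\in\RR,\\ u(0)=u_0\in H_0^1(\Omega),\quad u'(0)=u_1\in L^2(\Omega).\end{cases}
\end{equation}
Here $A$ is the Dirichlet Laplacian in the exterior $\Omega=\RR^n\setminus\cO$ of a compact obstacle, $n\geq3$ is odd, and $C(\cdot)$, $S(\cdot)$ are the cosine and sine families generated by $A$. The data have bounded support.

The resolvent $R_A(\lambda)=(\lambda^2-A)^{-1}$, $\re\lambda>0$, has a meromorphic extension $R_A^\infty(\lambda):L^2_{\rm comp}\to L^2_{\rm loc}$ to $\CC$. Its poles are the \textit{resonances}, and we denote their set by $\cN$. By a \textit{resonant wave} we mean a finite linear combination of the solutions
\begin{equation}\label{reswave}
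\Res_{\lambda=\mu}\,(\lambda-\mu)^ke^{\lambda t}R_A^\infty(\lambda)g,\qquad\mu\in\cN,\quad k\geq0,\quad g\in L^2_{\rm comp}.
\end{equation}
To a solution of \eqref{Cauchy} one attaches the formal series of resonant waves
\begin{equation}\label{series}
u(t)\sim\sum_{\mu\in\cN}\Res_{\lambda=\mu}\,e^{\lambda t}R_A^\infty(\lambda)(\lambda u_0+u_1).
\end{equation}
For non-trapping obstacles this is an asymptotic expansion as $t\to\infty$, see \cite{LP,V,DZ}. Latushkin and Pogan \cite{LaPo} obtained such expansions for general generators of cosine families. They invert the Laplace transform of the wave and move the contour to the left, working with a continuation of the resolvent that takes values in a Fr\'echet space. We use their notation, and a similar contour shift appears in Lemma~\ref{l6.1}.

Each of these expansions has a remainder, and an asymptotic series does not see a term that decays faster than all exponentials. The \textit{completeness problem} asks whether such a term can survive at late times. In dual form, it asks whether the resonant waves span the late part of every wave. The question goes back to the theory of Lax and Phillips \cite{LP}. In the singularity expansion method of Baum \cite{Baum} it is the question of the ``entire function'' that has to be added to the pole series; see the survey \cite{Ramm}.

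Positive answers are available when the problem reduces to ordinary differential equations. This is the case for balls \cite{W} and for radial potentials \cite{Regge}, and it is the setting of the recent mode sums for black holes in \cite{ACW}. We know of no published completeness theorem for a Dirichlet obstacle in dimension $n\geq3$ other than a ball. Results that count resonances, such as \cite{SZ99} for convex obstacles or \cite{Cun} for generic potentials, do not give completeness. Nor is completeness automatic, since a complex potential may have no resonances at all \cite{Chr}.

We solve the problem for every convex body of revolution. Put $d(x)=\dist(x,\cO)$, and let the data be supported in $\{d\leq a\}$. Our first result is the equivalence
\begin{equation}\label{aim1}
\text{all terms of \eqref{series} vanish}\quad\Longleftrightarrow\quad u(t,x)=0\ \text{ for }t>a+d(x).
\end{equation}
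Thus the series \eqref{series} determines the wave in the region $t>a+d(x)$. Our second result is that for arbitrary data there are resonant waves $w_k$ such that
\begin{equation}\label{aim2}
w_k\to u\quad\text{in local energy in the region }t>a+d(x).
\end{equation}
The time $a+d(x)$ is the time needed to travel from the farthest point of the data to the obstacle, plus the time needed to travel from the obstacle to $x$. The obstacle may have edges, vertices and flat faces. We do not treat general obstacles without symmetry, and we do not claim that the series \eqref{series} itself converges.

To explain the proof, suppose that the terms of \eqref{series} vanish. Then the Laplace transform $p(\lambda)$ of the normal derivative of $u$ on $\partial\cO$ is entire. The contour of inversion can be moved to $\re\lambda=-\infty$ once we know that $p$ has exponential type. We obtain this from three estimates:
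\begin{align}
\log^+\|p(\lambda)\|&\leq C|\lambda|^2&&\text{in the left half-plane},\label{e1}\\
\log^+\|p(\lambda)\|&\leq o(\theta)|\lambda|^2&&\text{for }|\re\lambda|\leq\theta|\im\lambda|,\quad\theta\to0,\label{e2}\\
\textstyle\int_0^\sigma\|p(-s)\|\rmd s&\leq Ce^{C\sigma}&&\text{for }\sigma>0.\label{e3}
\end{align}
The first two hold for large $|\lambda|$ in each rotational mode. Estimate \eqref{e3} comes from a Rellich identity, which turns into a Riccati inequality on the negative axis. A large solution of this inequality blows up, and an entire function cannot do so. The negative axis cuts the left half-plane into two quadrants, where order two is exactly critical for the Phragm\'en--Lindel\"of principle. The critical growth, that of $e^{\rmi c\lambda^2}$, is excluded by \eqref{e2}, and this is where convexity is used.

Several ingredients have a history. The Phragm\'en--Lindel\"of approach to completeness is due to Keldysh, see \cite{GK}. Statement \eqref{aim1} is modeled on Henry's theorem \cite{Henry} about small solutions of delay equations. Lax and Phillips \cite{LP69} discovered that star-shapedness gives monotonicity on the negative axis, and used it to count resonances there. The determinant bound behind \eqref{e1} follows Melrose \cite{Mel}. Complex scaling by the gradient of a convex function, which is behind \eqref{e2}, comes from Sj\"ostrand and Zworski \cite{SZ93}. What we add is the use of this monotonicity to bound entire solutions, the estimate \eqref{e2} without any condition on the curvature, and the resulting time in \eqref{aim1}.

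\smallskip
\noindent\textbf{Plan of the paper.} Section~\ref{s2} collects known facts and introduces $p$. Estimates \eqref{e1}, \eqref{e2} and \eqref{e3} are proved in Sections~\ref{s3}, \ref{s4} and \ref{s5}, respectively. Section~\ref{s6} contains the main results, Theorem~\ref{t6.3} and Theorem~\ref{t6.4}. Examples are given in Section~\ref{s7}.

\smallskip
\noindent\textbf{A glossary of notation.} The symbol $\|\cdot\|$ stands for the norm of $L^2(\Omega)$ or $L^2(\partial\cO)$, or for an operator norm. We write $H^{\pm1/2}=H^{\pm1/2}(\partial\cO)$, and $\gamma$ is the trace on $\partial\cO$. The unit normal $\nu$ points into $\Omega$. The spaces $L^2_{\rm comp}$ and $L^2_{\rm loc}$ refer to compact subsets of $\overline\Omega$. We set $\cL_b=\{x\in\Omega:d(x)<b\}$, $\langle\lambda\rangle=1+|\lambda|$, $a_-=\max\{-a,0\}$ and $\log^\pm=\max\{\pm\log,0\}$. The singular values of $K$ are $s_j(K)$, and $D(z,r)$ is an open disc. The letter $C$ without an argument denotes a constant that may change from line to line.

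\section{Preliminaries}\label{s2}

\subsection{The obstacle and the resolvent}
Our standing assumption is the following.

\smallskip
\noindent\textbf{Hypothesis (O).} The dimension $n\geq3$ is odd. The set $\cO\subset\RR^n$ is compact and convex, contains $0$ in its interior, and is invariant under the rotations about the $x_n$-axis.

\smallskip
In particular, $\partial\cO$ is Lipschitz and $x\cdot\nu\geq c_0>0$ almost everywhere on $\partial\cO$.

\begin{remark}\label{r2.1}
We use the following known results.
\begin{enumerate}
\item[(i)] The free resolvent $R_0(\lambda)=(\lambda^2-\Delta)^{-1}$ extends to an entire family. For $\chi\in C_0^\infty(\RR^n)$ and $s\in\{-1,0\}$,
\begin{equation}\label{free}
\|\chi R_0(\lambda)\chi\|_{H^s\to H^{s+2}}\leq C\langle\lambda\rangle e^{C(\re\lambda)_-}.
\end{equation}
The kernel of $R_0(-\lambda)-R_0(\lambda)$ is $c_n\lambda^{n-2}\int_{\Sp^{n-1}}e^{\lambda\omega\cdot(x-y)}\rmd\omega$. See \cite[Section 3.1]{DZ}; the case $s=-1$ follows from $s=0$ by duality and interpolation.
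\item[(ii)] The extension $R_A^\infty$ exists, and $\chi R_A^\infty(\lambda)g$ is meromorphic with values in $\dom(A)$ whenever $\chi\in C_0^\infty(\RR^n)$ and $g\in L^2_{\rm comp}$, see \cite[Section 4.2]{DZ}. By analytic continuation, $\int g_1R_A^\infty(\lambda)g_2=\int g_2R_A^\infty(\lambda)g_1$ and $R_A^\infty(\bar\lambda)\bar g=\overline{R_A^\infty(\lambda)g}$.
\item[(iii)] If $w\in\dom(A)$, then $\partial_\nu w\in L^2(\partial\cO)$ and $\|\partial_\nu w\|\leq C(\|w\|+\|Aw\|)$. If in addition $w$ is real, and $w$ and $\nabla w$ decay exponentially, then the Rellich identity holds:
\begin{equation}\label{Rellich}
2\int_\Omega\Delta w\,(x\cdot\nabla w)=(n-2)\int_\Omega|\nabla w|^2-\int_{\partial\cO}(x\cdot\nu)(\partial_\nu w)^2.
\end{equation}
For Lipschitz boundaries see \cite[Theorem 4.24]{McL} and \cite{MS}.
\item[(iv)] If $K$ is of trace class, then $|\det(I+K)|$ and $|\det(I+K)|\,\|(I+K)^{-1}\|$ are both at most $\prod_j(1+s_j(K))$, see \cite[Chapters IV, V]{GK}.
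\end{enumerate}
\end{remark}

Let $\cV(\lambda)=\gamma R_0(\lambda)\gamma^*:H^{-1/2}\to H^{1/2}$ be the single layer operator. The next lemma is classical \cite{BH}.

\begin{lemma}\label{l2.2}
The operator $\cV(\lambda)$ is invertible outside a discrete subset of $\CC$. For $\re\lambda\geq1$ it is invertible, and $\|\cV(\lambda)^{-1}\|\leq C|\lambda|^3$.
\end{lemma}
\begin{proof}
Let $\re\lambda\geq1$ and $w=R_0(\lambda)\gamma^*\varphi$. Put $e=\int_{\RR^n}(|\nabla w|^2+|\lambda|^2|w|^2)$. Then
\[
\re\Big(\bar\lambda\int_{\partial\cO}\varphi\,\overline{\cV(\lambda)\varphi}\Big)=e\re\lambda,\qquad\|\varphi\|_{H^{-1/2}}\leq C\|(\lambda^2-\Delta)w\|_{H^{-1}}\leq C|\lambda|e^{1/2}.
\]
The Lax--Milgram lemma gives the second assertion. For any $\lambda$, the difference $R_0(\lambda)-R_0(1)$ maps $H^{-1}_{\rm comp}$ to $H^3_{\rm loc}$, so $\cV(\lambda)-\cV(1)$ is compact. The analytic Fredholm theorem gives the first assertion.
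\end{proof}

\subsection{Rotational modes}
Write $x=(x',x_n)$. Let $\Pi_m$, $m\geq0$, be the projection onto the functions that depend on $x'/|x'|$ through spherical harmonics of degree $m$. Let $N_m$ be the dimension of the space of these harmonics. The projection $\Pi_m$ is an average of rotations with a real weight. It therefore preserves real functions and commutes with $A$, $R_0$, $R_A^\infty$ and $\cV$. In the range of $\Pi_m$ the dimension counts are those of a planar problem.

\begin{lemma}\label{l2.3}
Assume Hypothesis (O), and fix $m\geq0$ and $0<b\leq1$.
\begin{enumerate}
\item[(i)] The polynomials of degree at most $k$ on $\Sp^{n-1}$ that lie in the range of $\Pi_m$ form a space of dimension at most $N_m(k+1)$.
\item[(ii)] The Dirichlet Laplacian $-\Delta$ on $\Pi_mL^2(\cL_b)$ has $\alpha_bE+o(E)$ eigenvalues below $E$ as $E\to\infty$. Here $\alpha_b\leq Cb$, with $C$ independent of $b$.
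\end{enumerate}
\end{lemma}
\begin{proof}
The space in (i) is spanned by the functions $Y(\omega')\omega_n^j$, where $j\leq k$ and $Y$ is a homogeneous harmonic polynomial of degree $m$.

For (ii), put $\varrho=|x'|$. Multiplication by $\varrho^{(n-2)/2}$ turns the operator into $N_m$ copies of $-\partial_\varrho^2-\partial_{x_n}^2+c\varrho^{-2}$ on the meridian section $\Sigma_b$ of $\cL_b$. We cut along $\varrho=\eps$ and use Dirichlet--Neumann bracketing. In $\varrho>\eps$ the potential is bounded, so the planar Weyl law applies. Functions on the part $\varrho<\eps$ extend by zero to a cylinder $\{|x'|<\eps,\ |x_n|<C\}$. There, separation of variables gives at most $C\eps E+o(E)$ eigenvalues in the range of $\Pi_m$. Letting $\eps\to0$ we get $\alpha_b=N_m|\Sigma_b|/4\pi$. Steiner's formula for planar convex sets gives $|\Sigma_b|\leq Cb$.
\end{proof}

\subsection{Waves without resonant terms}
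It is convenient to work with sources instead of Cauchy data. For $F\in L^2(\RR\times\Omega)$ with bounded support we define
\begin{equation}\label{def-u}
u(t)=\int_{-\infty}^tS(t-s)F(s)\rmd s,\qquad f(\lambda)=\int_\RR e^{-\lambda t}F(t)\rmd t,\qquad U(\lambda)=R_A^\infty(\lambda)f(\lambda).
\end{equation}
For $\re\lambda>0$ the function $U$ is the Laplace transform of $u$. In Sections~\ref{s3}--\ref{s5} we assume:

\smallskip
\noindent\textbf{Hypothesis (F).} The source $F$ is real and has bounded support. It belongs to $C_0^\infty((0,\infty);L^2(\Omega))$ and satisfies $\Pi_mF=F$ for some $m$. The function $U$ is entire.

\smallskip
Constants may depend on $\cO$, $m$ and $F$. We have $\|f(\lambda)\|+\|f'(\lambda)\|\leq Ce^{C(\re\lambda)_-}$. The function $u$ is smooth in $t$ with values in $\dom(A)$, and it grows at most polynomially. We put
\[
p(\lambda)=\partial_\nu U(\lambda)\in L^2(\partial\cO),\qquad v(\lambda)=\log^+\|p(\lambda)\|.
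\]
Then $p$ is entire, $v$ is subharmonic, and $p(\bar\lambda)=\overline{p(\lambda)}$.

\begin{lemma}\label{l2.4}
Assume Hypotheses (O) and (F). For all $\lambda\in\CC$ and $b>0$,
\begin{align}
\cV(\lambda)p(\lambda)&=\gamma R_0(\lambda)f(\lambda),\label{bie}\\
\|U(\lambda)\|_{H^1(\cL_b)}&\leq C_b\langle\lambda\rangle e^{C_b(\re\lambda)_-}\big(1+\|p(\lambda)\|_{H^{-1/2}}\big),\label{U-p}\\
\|p(\lambda)\|&\leq C_b\langle\lambda\rangle^2\big(\|U(\lambda)\|_{L^2(\cL_b)}+\|f(\lambda)\|\big).\label{p-U}
\end{align}
Moreover, $\|p(\lambda)\|\leq C|\lambda|^2$ for $\re\lambda\geq1$.
\end{lemma}
\begin{proof}
Extend $U$ and $f$ by zero to $\cO$. Then $(\lambda^2-\Delta)U=f-\gamma^*p$ in $\RR^n$. Hence $U=R_0(\lambda)(f-\gamma^*p)$ for $\re\lambda>0$, and by continuation for all $\lambda$. Taking the trace gives \eqref{bie}, and \eqref{free} gives \eqref{U-p}. For \eqref{p-U}, apply Remark~\ref{r2.1}(iii) to a cutoff of $U$ and use Caccioppoli's inequality. The last bound follows from \eqref{p-U} and $\|R_A(\lambda)\|\leq(|\lambda|\re\lambda)^{-1}$.
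\end{proof}

\section{Growth in the left half-plane}\label{s3}

We first prove \eqref{e1} away from the imaginary axis.

\begin{proposition}\label{p3.1}
Assume Hypotheses (O) and (F). For each $\eps>0$ there is $C_\eps$ such that $v(\lambda)\leq C_\eps\langle\lambda\rangle^2$ whenever $\re\lambda\leq-\eps|\lambda|$.
\end{proposition}
\begin{proof}
Let $\re\lambda\geq1$. By Remark~\ref{r2.1}(i), on the space $\Pi_mH^{-1/2}$ we have
\[
\cV(\lambda)^{-1}\cV(-\lambda)=I+K(\lambda),\qquad K(\lambda)=c_n\lambda^{n-2}\cV(\lambda)^{-1}E_+E_-,
\]
where
\[
E_-\varphi(\omega)=\int_{\partial\cO}e^{-\lambda\omega\cdot y}\varphi(y),\qquad E_+a(x)=\int_{\Sp^{n-1}}e^{\lambda\omega\cdot x}a(\omega)\rmd\omega.
\]
The operators $E_-:H^{-1/2}\to L^2(\Sp^{n-1})$ and $E_+:L^2(\Sp^{n-1})\to H^{1/2}$ have norms at most $Ce^{C|\lambda|}$. In $E_-$, replace the exponential by its Taylor polynomial of degree $k$. The error has norm at most $Ce^{C|\lambda|-k}$. The new operator commutes with rotations, so its rank is at most $N_m(k+1)$ by Lemma~\ref{l2.3}(i). With Lemma~\ref{l2.2} this gives
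\[
s_j(K(\lambda))\leq C\exp\big(C|\lambda|-j/N_m\big),\qquad\prod_j\big(1+s_j(K(\lambda))\big)\leq e^{C|\lambda|^2}.
\]

The function $D_0(\lambda)=\det(I+K(\lambda))$ is holomorphic for $\re\lambda>1$, and $D_0\not\equiv0$ by Lemma~\ref{l2.2}. By \eqref{bie},
\[
(I+K(\lambda))p(-\lambda)=\cV(\lambda)^{-1}\gamma R_0(-\lambda)f(-\lambda).
\]
Remark~\ref{r2.1}(iv) now bounds the $H^{-1/2}$ norm of $p(-\lambda)$, and \eqref{U-p}, \eqref{p-U} convert this to the $L^2$ norm. We obtain
\begin{equation}\label{3.1}
\log|D_0(\lambda)|\leq C|\lambda|^2,\qquad v(-\lambda)\leq C|\lambda|^2+\log^-|D_0(\lambda)|.
\end{equation}

Carleman's formula \cite[Section 3.7]{T} for the function $g(z)=D_0(2+z)$ gives, for $R\geq2$,
\[
\frac1{\pi R}\int_{-\pi/2}^{\pi/2}\log|g(Re^{\rmi\varphi})|\cos\varphi\rmd\varphi+\frac1{2\pi}\int_1^R\Big(\frac1{y^2}-\frac1{R^2}\Big)\log|g(\rmi y)g(-\rmi y)|\rmd y\geq-C.
\]
The second term is at most $CR$. Hence $\int\log^-|g(Re^{\rmi\varphi})|\cos\varphi\rmd\varphi\leq CR^2$, and by \eqref{3.1}
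\[
\int_{-\pi/2}^{\pi/2}v(-2-Re^{\rmi\varphi})\cos\varphi\rmd\varphi\leq CR^2.
\]
If $\re\lambda\leq-\eps|\lambda|$ and $|\lambda|$ is large, it follows that the mean of $v$ over $D(\lambda,\eps|\lambda|/2)$ is at most $C_\eps|\lambda|^2$. Since $v$ is subharmonic, the proposition follows.
\end{proof}

\section{Estimates near the imaginary axis}\label{s4}

In this section we prove \eqref{e2}. There are three parameters, chosen in this order: a small $\delta>0$, then a small $\theta>0$, then a large $r$. Constants $C$ do not depend on any of them. Constants $C_\delta$ and $c_\delta$ may depend on $\delta$.

\subsection{Complex scaling outside a thin layer}

\begin{lemma}\label{l4.1}
Assume Hypothesis (O). There is a rotation invariant function $\phi\in C^\infty(\RR^n)$ that vanishes on $\{d\leq2\delta\}$, and whose Hessian $B$ satisfies
\[
0\leq B\leq I,\qquad|\nabla B|+|\nabla^2B|\leq C,\qquad B\geq c_\delta I>0\ \text{ on }\{d\geq3\delta\}.
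\]
\end{lemma}
\begin{proof}
Let $h(\omega)=\max_{y\in\cO}y\cdot\omega$. Fix a smooth function $\psi$ that vanishes on $(-\infty,0]$, such that $\psi''$ is nondecreasing, positive on $(0,\infty)$, and equal to $1$ on $[1,\infty)$. Put
\[
\phi(x)=\frac1{|\Sp^{n-1}|}\int_{\Sp^{n-1}}\psi\big(x\cdot\omega-h(\omega)-2\delta\big)\rmd\omega.
\]
Since $x\cdot\omega-h(\omega)\leq d(x)$, only the last inequality needs proof. Let $d=d(x)\geq3\delta$, and let $\omega_0$ be the unit vector pointing to $x$ from the nearest point of $\cO$. Then
\[
x\cdot\omega-h(\omega)=\min_{y\in\cO}(x-y)\cdot\omega\geq d-(d+\diam\cO)|\omega-\omega_0|.
\]
The right side is at least $5\delta/2$ on a cap about $\omega_0$ whose radius is bounded below in terms of $\delta$. So $B(x)$ dominates a positive multiple, depending only on $\delta$, of the integral of $\omega\otimes\omega$ over this cap.
\end{proof}

For small real $s$, the map $x\mapsto x+s\nabla\phi(x)$ is a diffeomorphism of $\Omega$ with bounded derivatives, and it is the identity on $\cL_{2\delta}$. Composition with it conjugates $-A$ to
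\[
P_sw=-\Div\big((I+sB)^{-2}\nabla w\big)+b_s\cdot\nabla w,\qquad b_s=-(I+sB)^{-2}\nabla\log\det(I+sB).
\]
For small complex $s$ we define $P_s$ by the corresponding form on $H_0^1(\Omega)$. We use the operator
\[
P=P_{-\rmi\tau},\qquad\tau=\sqrt\theta,
\]
which commutes with $\Pi_m$. Its first order coefficient is bounded by $C$. Its matrix $M=(I-\rmi\tau B)^{-2}$ satisfies
\begin{equation}\label{M}
\re M\geq\tfrac12I,\qquad\im M\geq\tau B,\qquad|M-I-2\rmi\tau B|\leq C\theta,\qquad|\nabla M|\leq C.
\end{equation}
On $\cL_{2\delta}$ we have $P=-\Delta$.

\begin{lemma}\label{l4.2}
There is $C_0\geq1$ such that the following holds for $\re\lambda\geq C_0$ and $\im\lambda\geq0$.
\begin{enumerate}
\item[(i)] The operator $P+\lambda^2$ is invertible, and $\|(P+\lambda^2)^{-1}\|\leq4/(|\lambda|\re\lambda)$.
\item[(ii)] If $g\in L^2(\Omega)$ vanishes outside $\cL_{2\delta}$, then $(P+\lambda^2)^{-1}g=R_A(\lambda)g$ on $\cL_{2\delta}$.
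\end{enumerate}
\end{lemma}
\begin{proof}
By the first two inequalities in \eqref{M},
\[
\re\big(\bar\lambda\langle(P+\lambda^2)w,w\rangle\big)\geq\re\lambda\big(\tfrac12\|\nabla w\|^2+|\lambda|^2\|w\|^2\big)-C|\lambda|\,\|\nabla w\|\,\|w\|.
\]
For $\re\lambda\geq C_0$ this is at least $\frac14\re\lambda\,(\|\nabla w\|^2+|\lambda|^2\|w\|^2)$, which proves (i). For large positive $\lambda$, the operator $(P_s+\lambda^2)^{-1}$ is holomorphic in $s$ in a fixed disc about $0$. For real $s$ it satisfies (ii), because the change of variables is the identity on $\cL_{2\delta}$. Continuation in $s$, and then in $\lambda$, proves (ii).
\end{proof}

\subsection{Counting quasimodes}
The next lemma says that a quasimode of $P$ lives in a thin layer around $\cO$ and in a thin energy shell. The two restrictions give the factors $\delta$ and $\theta$.

\begin{lemma}\label{l4.3}
Assume Hypothesis (O). Let $\delta<1/4$, let $\theta$ be small depending on $\delta$, and let $r$ be large depending on $\delta$ and $\theta$. Suppose that $E$ is a subspace of $\Pi_m\dom(P)$ on which
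\[
\|(P-r^2)w\|\leq20\,\theta r^2\|w\|.
\]
Then $\dim E\leq C\delta\theta r^2$.
\end{lemma}
\begin{proof}
Let $w\in E$ and $\|w\|=1$.

\textit{Step 1: localization in space.} Take the real and imaginary parts of $\langle(P-r^2)w,w\rangle$. By \eqref{M},
\[
\|\nabla w\|\leq3r,\qquad\tau\int_\Omega B\nabla w\cdot\nabla\bar w\leq20\theta r^2+Cr.
\]
Hence $\int_{\{d\geq3\delta\}}|\nabla w|^2\leq C_\delta\sqrt\theta\,r^2$. Choose a smooth rotation invariant function $\chi$ with values in $[0,1]$, equal to $1$ on $\{d\leq3\delta\}$ and supported in $\{d<4\delta\}$. Pairing $(P-r^2)w$ with $(1-\chi)^2w$ gives
\[
r^2\|(1-\chi)w\|^2\leq C\int_{\{d\geq3\delta\}}|\nabla w|^2+20\theta r^2+C_\delta r.
\]
For small $\theta$ and large $r$ the right side is at most $r^2/4$. Thus
\begin{equation}\label{space}
\|\chi w\|\geq\tfrac12.
\end{equation}

\textit{Step 2: localization in energy.} Let $\chi_1$ be smooth, equal to $0$ near $\cO$ and to $1$ on $\{d\geq\delta\}$. By elliptic regularity, $w_1=\chi_1w\in H^2(\RR^n)$. Moreover,
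\[
\|\nabla^2w_1\|=\|\Delta w_1\|\leq\|Pw_1\|+C\tau\|\nabla^2w_1\|+C\|\nabla w_1\|,\qquad\|Pw_1\|\leq2r^2+C_\delta r.
\]
So $\|\nabla^2w_1\|\leq Cr^2$. Put $Lw=-\Div(B\nabla w)$. The coefficients of $P+\Delta$ are supported where $w=w_1$. Therefore \eqref{M} gives
\begin{equation}\label{4.3}
\|(-\Delta-r^2)w+2\rmi\tau Lw\|\leq C\theta r^2.
\end{equation}
The number $\langle w,Lw\rangle$ is real. Also,
\[
\langle-\Delta w,Lw\rangle=\sum_{i,j,k}\int\partial_i\partial_kw_1\;\partial_k\big(B_{ij}\partial_j\bar w_1\big).
\]
The terms in which $B$ is not differentiated have a real sum, and the other terms are bounded by $Cr^3$. Expanding the square of \eqref{4.3}, we find
\[
\|(\Delta+r^2)w\|^2\leq C\theta^2r^4+Cr^3.
\]
Since $\|[\Delta,\chi]w\|\leq C_\delta r$, this and \eqref{space} yield
\begin{equation}\label{energy}
\|(\Delta+r^2)\chi w\|\leq C_1\theta r^2\|\chi w\|,
\end{equation}
where $C_1$ is independent of $\delta$, $\theta$ and $r$.

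\textit{Step 3: the count.} By \eqref{space}, the space $\chi E$ has the same dimension as $E$. It lies in the domain of the Dirichlet Laplacian on $\Pi_mL^2(\cL_{4\delta})$. By \eqref{energy} and the spectral theorem, its dimension is at most the number of eigenvalues of this operator within distance $2C_1\theta r^2$ of $r^2$. By Lemma~\ref{l2.3}(ii) this number is $4C_1\alpha_{4\delta}\theta r^2+o(r^2)$, which is at most $C\delta\theta r^2$ for large $r$.
\end{proof}

\begin{proposition}\label{p4.4}
Assume Hypotheses (O) and (F). For each $\eta>0$ there is $\theta\in(0,1]$ such that
\[
v(\lambda)\leq\eta\,\theta\,(\im\lambda)^2\quad\text{whenever }|\re\lambda|\leq\theta|\im\lambda|\text{ and }|\lambda|\text{ is large}.
\]
\end{proposition}
\begin{proof}
By symmetry it suffices to consider $\im\lambda>0$. Take $\delta,\theta,r$ as in Lemma~\ref{l4.3}, with $\theta\leq1/10$ and $\theta r>C_0$. Set
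\[
\lambda_0=\theta r+\rmi r,\qquad\cD=D(\lambda_0,3\theta r),\qquad z=\lambda^2-\lambda_0^2.
\]
Then $|\lambda_0^2+r^2|\leq3\theta r^2$, and $|z|\leq8\theta r^2$ for $\lambda\in\cD$. All operators below act on $\Pi_mL^2(\Omega)$.

By Lemma~\ref{l4.2}(i), the operator $G=(P+\lambda_0^2)^{-1}$ has norm at most $4/(\theta r^2)$. Let $J$ be the spectral projection of $(G^*G)^{1/2}$ for the interval $(1/(16\theta r^2),\infty)$. The range of $GJ$ satisfies the hypothesis of Lemma~\ref{l4.3}. Hence
\[
G=G_1+G_2,\qquad N:=\operatorname{rank}G_1\leq C\delta\theta r^2,\qquad\|G_2\|\leq\frac1{16\theta r^2},
\]
with $G_1=GJ$. For $\lambda\in\cD$ we can factor
\[
P+\lambda^2=(I+K_1)(I+zG_2)(P+\lambda_0^2),\qquad K_1=zG_1(I+zG_2)^{-1}.
\]
The operator $K_1$ has rank at most $N$ and norm at most $64$. Put $D_1(\lambda)=\det(I+K_1)$. By Remark~\ref{r2.1}(iv),
\begin{equation}\label{D1}
D_1(\lambda_0)=1,\qquad|D_1(\lambda)|\leq65^N,\qquad|D_1(\lambda)|\,\|(P+\lambda^2)^{-1}\|\leq2\|G\|\,65^N.
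\end{equation}
In particular, $(P+\lambda^2)^{-1}$ is meromorphic in $\cD$, and Lemma~\ref{l4.2}(ii) persists there with $R_A^\infty$ in place of $R_A$.

Next we move the source into the layer. Let $\chi_0$ be smooth and rotation invariant, equal to $1$ on $\{d\leq\delta\}$ and supported in $\{d<2\delta\}$. Then
\[
U=(1-\chi_0)R_0(\lambda)f+R_A^\infty(\lambda)g,\qquad g=\chi_0f-[\Delta,\chi_0]R_0(\lambda)f.
\]
This is checked directly for $\re\lambda>0$ and follows in general by continuation. The function $g$ vanishes outside $\cL_{2\delta}$, and $\|g\|\leq C_\delta e^{Cr}$ in $\cD$. Hence $U=(P+\lambda^2)^{-1}g$ on $\cL_\delta$. From \eqref{p-U} and \eqref{D1} we get
\[
v(\lambda)\leq N\log65+Cr+\log^-|D_1(\lambda)|,\qquad\lambda\in\cD.
\]

The mean of $\log|D_1|$ over $\cD$ is nonnegative, since $D_1(\lambda_0)=1$. So the mean of $\log^-|D_1|$ is at most $N\log65$, and the mean of $v$ is at most $C\delta\theta r^2$ for large $r$. If $\im\lambda=r$ and $|\re\lambda|\leq\theta r$, then $D(\lambda,\theta r)\subset\cD$. By subharmonicity, $v(\lambda)\leq9C\delta\theta r^2$. It remains to choose $\delta$ so that $9C\delta\leq\eta$.
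\end{proof}

\section{Estimates along the negative axis}\label{s5}

The only geometric property used in this section is $x\cdot\nu\geq c_0$. We introduce three entire functions, defined without complex conjugation:
\begin{gather*}
Q(\lambda)=\int_{\partial\cO}(x\cdot\nu)\,p(\lambda)^2,\qquad\Phi(\lambda)=\int_\Omega f(\lambda)U(\lambda),\\
\Theta(\lambda)=(n-2)\Phi(\lambda)+2\lambda\int_\Omega f'(\lambda)U(\lambda)+2\int_\Omega f(\lambda)\,x\cdot\nabla U(\lambda).
\end{gather*}
All the integrals are taken over a fixed bounded set.

\begin{lemma}\label{l5.1}
Assume Hypotheses (O) and (F). Then
\begin{equation}\label{key}
Q(\lambda)+\lambda\Phi'(\lambda)=\Theta(\lambda)\qquad\text{for all }\lambda\in\CC.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to consider $\lambda>0$. Then $U$ is real and decays exponentially, together with its gradient. We substitute $\Delta U=\lambda^2U-f$ in \eqref{Rellich} and use
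\[
2\int U\,x\cdot\nabla U=-n\int U^2,\qquad\int\big(|\nabla U|^2+\lambda^2U^2\big)=\Phi.
\]
The result is
\[
Q=(n-2)\Phi+2\lambda^2\int U^2+2\int f\,x\cdot\nabla U.
\]
Since $R_A'(\lambda)=-2\lambda R_A(\lambda)^2$, we also have $\Phi'=2\int f'U-2\lambda\int U^2$. Eliminating $\int U^2$ gives \eqref{key}.
\end{proof}

The term $\int U^2$ has no meaning for $\re\lambda<0$, but it does not appear in \eqref{key}. On the negative axis $p$ is real, so
\begin{equation}\label{pos}
Q(-\sigma)\geq c_0\|p(-\sigma)\|^2.
\end{equation}
The other terms of \eqref{key} are only linear in $U$. This leads to \eqref{e3}.

\begin{proposition}\label{p5.2}
Assume Hypotheses (O) and (F). Then $\int_0^\sigma\|p(-s)\|\rmd s\leq Ce^{C\sigma}$ for all $\sigma>0$.
\end{proposition}
\begin{proof}
Let $\sigma\geq1$ and put $Y(\sigma)=-\Phi(-\sigma)$, which is real. Identity \eqref{key} reads $\sigma Y'(\sigma)=Q(-\sigma)-\Theta(-\sigma)$. By \eqref{U-p},
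\begin{equation}\label{linear}
|Y(\sigma)|+|\Theta(-\sigma)|\leq e^{C\sigma}\big(1+\|p(-\sigma)\|\big).
\end{equation}
Together with \eqref{pos} this gives
\begin{equation}\label{Y1}
\sigma Y'(\sigma)\geq\frac{c_0}2\|p(-\sigma)\|^2-e^{C\sigma}.
\end{equation}
Using \eqref{linear} once more, we obtain for some constant $k$ the Riccati inequality
\[
Y'(\sigma)\geq e^{-k\sigma}Y(\sigma)^2-e^{k\sigma},\qquad\sigma\geq1.
\]

Fix $\sigma_0\geq1$ and put $\Lambda=e^{k(\sigma_0+1)}$. Suppose that $Y(\sigma_0)>2\Lambda$. On $[\sigma_0,\sigma_0+1]$ we have $Y'\geq Y^2/\Lambda-\Lambda$, so $Y$ increases and $Y'\geq3Y^2/(4\Lambda)$. Then $Y$ becomes infinite before $\sigma_0+2/3$. This is impossible, because $\Phi$ is entire. Hence $Y(\sigma)\leq2e^{k(\sigma+1)}$ for all $\sigma\geq1$.

Dividing \eqref{Y1} by $\sigma$ and integrating, we get $\int_1^\sigma\|p(-s)\|^2\rmd s\leq Ce^{C\sigma}$. The Cauchy--Schwarz inequality finishes the proof.
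\end{proof}

\section{Extinction and completeness}\label{s6}

We now combine the three estimates and move the contour to infinity.

\begin{lemma}\label{l6.1}
Assume Hypotheses (O) and (F). Then $\partial_\nu u(t)=0$ for all large $t$.
\end{lemma}
\begin{proof}
Write $\lambda=1-\xi+\rmi y$ and consider the quadrant $\xi\geq0$, $y\geq0$. Let $q(\lambda)=\int_1^\lambda p(\zeta)\rmd\zeta$. By Lemma~\ref{l2.4} and Proposition~\ref{p5.2}, there is a constant $C_2$ such that the subharmonic function
\[
w(\lambda)=\log\|q(\lambda)\|-C_2\big(1+\xi+\log|\lambda-2|\big)
\]
is nonpositive on both edges of the quadrant. Propositions~\ref{p3.1} and \ref{p4.4} together give $w\leq C\langle\lambda\rangle^2$ in the whole quadrant.

Fix $\eta>0$ and take $\theta$ from Proposition~\ref{p4.4}. On the ray $\xi=\theta y/2$ we have
\[
w\leq2\eta\theta y^2+C_\eta=4\eta\xi y+C_\eta.
\]
The function $\xi y$ is harmonic. So $w-4\eta\xi y$ is subharmonic, and it is bounded above on this ray and on the two edges. The ray divides the quadrant into two sectors of opening less than $\pi/2$, and the growth is of order at most two. By the Phragm\'en--Lindel\"of principle, $w-4\eta\xi y$ is bounded above in each sector. The maximum principle in the quadrant then gives $w\leq4\eta\xi y$. Letting $\eta\to0$, we conclude that $w\leq0$.

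By symmetry the same bound holds for $y\leq0$. Cauchy's estimates and Lemma~\ref{l2.4} now give
\[
\|p(\lambda)\|\leq C\langle\lambda\rangle^Ce^{C(\re\lambda)_-},\qquad\lambda\in\CC.
\]
Let $\varphi\in C_0^\infty((-1,1))$, and let $\widehat\varphi$ be its Laplace transform. Since $p$ is entire, the inversion formula
\[
(\varphi*\partial_\nu u)(t)=\frac1{2\pi\rmi}\int_{\re\lambda=-\sigma}e^{\lambda t}\,\widehat\varphi(\lambda)\,p(\lambda)\rmd\lambda
\]
holds for every $\sigma>0$. Its right side is at most $C_\varphi e^{\sigma(C-t)}$, with $C$ independent of $\varphi$. Letting $\sigma\to\infty$ proves the lemma.
\end{proof}

A second use of \eqref{key} identifies the time of extinction.

\begin{theorem}\label{t6.2}
Assume Hypothesis (O). Let $F\in L^2(\RR\times\Omega)$ have bounded support contained in $\{t+d(x)\leq T\}$, and define $u$ and $U$ by \eqref{def-u}. If $U$ is entire, then $u(t,x)=0$ for $t>T+d(x)$.
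\end{theorem}
\begin{proof}
The function $U$ remains entire if we translate or mollify $F$ in time, take its real or imaginary part, or apply $\Pi_m$. Mollification increases $T$ by an arbitrarily small amount, and $\sum_m\Pi_m=I$. So we may assume Hypothesis (F). By Lemma~\ref{l6.1} there is a smallest number $T_*\geq T$ such that $\partial_\nu u(t)=0$ for $t\geq T_*$.

Extend $u$ by zero to $\cO$. Then $(\partial_t^2-\Delta)u=F-\gamma^*\partial_\nu u$, and the right side vanishes in the open set $\{t>T_*+d(x)\}$. We use John's global form of Holmgren's theorem, see \cite[Section 8.6]{H}: a solution of the wave equation in a double cone $\{|x-z|+|t-t_0|<R\}$ that vanishes near the axis $x=z$ vanishes in the whole double cone. Take $z$ in the interior of $\cO$, $t_0=T_*+R$, and let $R\to\infty$. These double cones cover the open set above, so
\begin{equation}\label{Tstar}
u(t,x)=0\qquad\text{for }t>T_*+d(x).
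\end{equation}

It remains to show that $T_*=T$. At a point $x$, the function $F$ is supported in $t\leq T-d(x)$, while $u$ and $\nabla u$ are supported in $t\leq T_*+d(x)$. In the integrals that define $\Phi$ and $\Theta$, the two terms $d(x)$ cancel. Thus, for $\sigma\geq1$,
\[
|\sigma\Phi'(-\sigma)|+|\Theta(-\sigma)|\leq C\sigma e^{\sigma(T+T_*)}.
\]
By \eqref{key} and \eqref{pos}, $\|p(-\sigma)\|\leq C\sigma^{1/2}e^{\sigma(T+T_*)/2}$. For a compactly supported function, the exponential growth rate of the Laplace transform along the negative axis equals the right endpoint of the support. This is the Paley--Wiener theorem combined with the Phragm\'en--Lindel\"of principle. Applying it to the scalar components of $\partial_\nu u$, we get $\partial_\nu u(t)=0$ for $t\geq(T+T_*)/2$. The minimality of $T_*$ gives $T_*\leq(T+T_*)/2$, that is, $T_*=T$.
\end{proof}

We are ready to prove \eqref{aim1} and \eqref{aim2}.

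\begin{theorem}\label{t6.3}
Assume Hypothesis (O). Let $u$ solve \eqref{Cauchy} with data supported in $\{d\leq a\}$. The following are equivalent:
\begin{enumerate}
\item[(i)] all terms of the series \eqref{series} vanish;
\item[(ii)] there is a nonempty bounded open set $\mathcal U\subset\Omega$ such that $\|u(t)\|_{L^2(\mathcal U)}=O(e^{-Nt})$ as $t\to\infty$, for every $N$;
\item[(iii)] $u(t,x)=0$ for $t>a+d(x)$.
\end{enumerate}
In particular, two such solutions with the same series \eqref{series} coincide for $t>a+d(x)$.
\end{theorem}
\begin{proof}
Assertion (i) says that $U(\lambda)=R_A^\infty(\lambda)(\lambda u_0+u_1)$ is entire. Clearly (iii) implies (ii).

Assume (ii). Then the restriction of $U$ to $\mathcal U$ is entire. If $U$ had a pole at $\mu$, its leading Laurent coefficient would solve $(\mu^2-\Delta)w=0$ in the connected set $\Omega$ and vanish on $\mathcal U$. It would then be zero by analyticity. This proves (i).

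Assume (i), and let $\varphi_\eps$ be a mollifier supported in $(-\eps,\eps)$. The convolution of $\varphi_\eps$ with $\mathbf 1_{t>0}\,u$ is given by \eqref{def-u} with $F=\varphi_\eps'u_0+\varphi_\eps u_1$. Its Laplace transform $\widehat\varphi_\eps U$ is entire. Theorem~\ref{t6.2} applies with $T=a+\eps$, and letting $\eps\to0$ gives (iii).
\end{proof}

\begin{theorem}\label{t6.4}
Assume Hypothesis (O). Let $u$ solve \eqref{Cauchy} with data supported in $\{d\leq a\}$. There are resonant waves $w_k$ such that
\[
\sup_{t_1\leq t\leq t_2}\Big(\|u(t)-w_k(t)\|_{H^1(\cL_b)}+\|u'(t)-w_k'(t)\|_{L^2(\cL_b)}\Big)\to0\quad\text{as }k\to\infty,
\]
whenever $b>0$ and $a+b<t_1<t_2$.
\end{theorem}
\begin{proof}
Let $\cZ=\{(t,x)\in\RR\times\overline\Omega:t>a+d(x)\}$. We first show that $u$ lies in the closure of the resonant waves in the Fr\'echet space $L^2_{\rm loc}(\cZ)$. Let $H\in L^2$ have compact support in $\cZ$, and suppose that $\iint Hw=0$ for every resonant wave $w$. By the Hahn--Banach theorem it suffices to show that $\iint Hu=0$.

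Put $F(t)=H(-t)$, so that $f(\lambda)=\int e^{\lambda t}H(t)\rmd t$. We test $H$ against \eqref{reswave} and use the symmetry of $R_A^\infty$. This gives
\[
\Res_{\lambda=\mu}\,(\lambda-\mu)^k\int_\Omega g\,R_A^\infty(\lambda)f(\lambda)=0\qquad\text{for all }\mu,\ k,\ g.
\]
So $R_A^\infty(\lambda)f(\lambda)$ is entire. The support of $F$ lies in $\{t+d(x)\leq-a-\eps\}$ for some $\eps>0$. By Theorem~\ref{t6.2}, the wave $\widetilde u$ generated by $F$ vanishes for $t>-\eps$ and $d(x)\leq a$. On the other hand,
\[
\widetilde u(0)=\int_0^\infty S(t)H(t)\rmd t,\qquad\widetilde u'(0)=\int_0^\infty C(t)H(t)\rmd t.
\]
The operators $C(t)$ and $S(t)$ are symmetric, and therefore
\[
\iint Hu=\int_\Omega\big(u_0\,\widetilde u'(0)+u_1\,\widetilde u(0)\big)=0.
\]

Now let $w_k\to u$ in $L^2_{\rm loc}(\cZ)$, and let $\varphi_\eps$ be a mollifier supported in $(-\eps,\eps)$. The time convolutions $\varphi_\eps*w_k$ are again resonant waves, as one sees by expanding $\widehat\varphi_\eps$ at $\mu$. Suppose that $a+b+\eps<t_1$. Then $\varphi_\eps*w_k\to\varphi_\eps*u$ with all time derivatives, in $L^2(\cL_{b'})$ for some $b'>b$, uniformly on $[t_1,t_2]$. The wave equation and Caccioppoli's inequality give convergence in $H^1(\cL_b)$. Finally, $\varphi_\eps*u\to u$ in the energy norm, locally uniformly in $t$. A diagonal sequence has the required property.
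\end{proof}

\section{Examples and applications}\label{s7}

\begin{example}\label{e7.1}
In $\RR^3$, Hypothesis (O) holds after a translation for prolate and oblate spheroids, finite circular cylinders and cones, half-balls and convex lenses. For each of these, the Laplace transform of a wave is determined by its principal parts, up to the transform of a wave that vanishes for $t>a+d(x)$. Thus, for scalar Dirichlet waves, the ``entire function'' of the singularity expansion method carries no information about late times.
\end{example}

\begin{example}\label{e7.2}
The time $a+d(x)$ cannot be improved in general. Let $\cO$ be the unit ball in $\RR^3$. On radial functions, $R_A(\lambda)$ is conjugate by the factor $|x|$ to the operator on the half-line with kernel
\[
\lambda^{-1}\sinh\big(\lambda\min\{d,d'\}\big)\,e^{-\lambda\max\{d,d'\}}.
\]
This kernel is entire. So radial waves have no resonant terms, and all resonant waves have zero spherical means. For $\varphi\in C_0^\infty((0,a))$, the radial wave
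\[
u(t,x)=\frac{\varphi(t+d(x))-\varphi(t-d(x))}{|x|}
\]
has data supported in $\{d\leq a\}$. For a suitable $\varphi$ it is nonzero at points with $t-d(x)$ as close to $a$ as we like. Hence Theorems~\ref{t6.3} and \ref{t6.4} fail in any region $t>a'+d(x)$ with $a'<a$.
\end{example}

\begin{remark}\label{r7.3}
Symmetry and convexity enter only through Propositions~\ref{p3.1} and \ref{p4.4}. This gives a weaker result for any Lipschitz obstacle with $x\cdot\nu\geq c_0>0$, in any odd dimension $n\geq3$. Suppose that, for some $b>0$,
\[
\|u(t)\|_{L^2(\cL_b)}=O(e^{-Nt^2})\quad\text{for every }N.
\]
Then $U$ is entire, as in the proof of Theorem~\ref{t6.3}. By \eqref{p-U}, $v(\lambda)=o(|\lambda|^2)$ for the mollified real and imaginary parts of $u$. So the conclusions of both propositions hold, with $\theta=1$. The arguments of Sections~\ref{s5} and \ref{s6} then show that $u=0$ for $t>a+d(x)$. Without symmetry, the determinant in Section~\ref{s3} gives only order $n$ in place of order two. For this reason we cannot replace the Gaussians by exponentials, and we leave the completeness problem for such obstacles open.
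\end{remark}

\end{document}
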